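\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[a4paper,hmargin=2cm,tmargin=3cm,bmargin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\d{{\rm d}}
\def\CP{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Toric Hermitian-Einstein instantons with $\lambda<0$]{On Chen-Teo and other toric Hermitian-Einstein instantons with negative cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify toric Poincar\'e-Einstein 4-manifolds that are compactified by a K\"ahler metric, assuming neither self-duality nor a separable ansatz. They correspond to labelled polygons satisfying two explicit inequalities, together with one free function on the conformal boundary. We list all the rod structures that occur. As applications, we show that every Chen-Teo instanton is the limit as $\lambda\to0$ of complete Hermitian-Einstein metrics with $\lambda<0$ on the same manifold, and that the anti-self-dual instantons of Araneda and of Calderbank-Singer are limits of Hermitian-Einstein metrics that are not anti-self-dual.
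\end{abstract}

\section{Introduction}

The Chen-Teo instanton \cite{CT} is a toric, Hermitian, Ricci-flat metric on $\CP^2\setminus S^1$. Araneda \cite{Ara} studied the problem of finding an analogue with $\Ric=\lambda g$, $\lambda\neq0$, that reduces to it as $\lambda\to0$. He found that the separable ansatz of Chen and Teo gives only the Pleba\'nski-Demia\'nski metric and a family with anti-self-dual (ASD) Weyl tensor. The latter contains complete metrics with $\lambda<0$ and one, two or three fixed points. He expected this family to be a limit of Hermitian-Einstein metrics that are not ASD, and left their construction open.

Hermitian non-K\"ahler Einstein metrics have been classified in the compact case by LeBrun \cite{LeB12}, and in the toric ALF case by Biquard and Gauduchon \cite{BG}. For $\lambda<0$ the known results are of three kinds. In the ASD case, Calderbank and Singer \cite{CS} constructed toric examples on resolutions of cyclic singularities with $c_1<0$, and Araneda, Lucietti and Rallabhandi \cite{ALR} proved a uniqueness theorem for those that extend to ALE K\"ahler manifolds. Outside the ASD case there are explicit families, of cohomogeneity one or of Pleba\'nski-Demia\'nski type, cf.\ \cite{OSD,AOS}. Finally, Li and Liu \cite{LL} solved a Dirichlet problem for conformally K\"ahler Poincar\'e-Einstein metrics on line bundles over surfaces of positive genus, see also \cite{LL2}. Theirs is the closest work to ours, and our boundary datum is the toric version of theirs. Their existence theorem does not cover genus zero or isolated fixed points, and both are unavoidable here.

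By a \emph{toric conformally K\"ahler Poincar\'e-Einstein manifold} we mean a compact connected K\"ahler surface $(\overline M,g_K,J)$ with non-empty boundary, an effective isometric Hamiltonian $T^2$-action, and an invariant boundary defining function $z$ such that $g=z^{-2}g_K$ is Einstein. We write $\lambda=-3\mu$. For a simply connected conformally K\"ahler Poincar\'e-Einstein metric that is not ASD, the K\"ahler metric is automatically a compactification \cite{LL}.

The classification uses the following objects. Let $P$ be a compact convex polygon in the half-plane $z\geq0$ of the plane $x=(z,y)$, with one edge $B$ on $z=0$. In anticlockwise order its vertices are $A_-,p_1,\dots,p_n,A_+$, where $A_\pm$ are the ends of $B$. The other edges $R_0,\dots,R_n$ are the \emph{rods}, and $\partial'P$ is their union. Given constants $\mu$ and $c$, let $q=(q_1,q_2)$ be a continuous map on $\partial'P\setminus\{A_\pm\}$ with
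\begin{equation}\label{datum}
q_1=\phi(z),\qquad \d q=\phi'(z)\,\d x,\qquad\text{where}\quad \phi(z):=\frac{\mu}{z}+cz^2 .
\end{equation}
This fixes $q$ up to one constant. On each rod, $\d\sigma:=q_1\d y-q_2\d z$ is a constant multiple of arc length. We call $(P,\mu,c,q)$ a \emph{datum} if $\mu>0$ and all these multiples are positive. The \emph{rod vector} $\nu_j$ is the inward normal of $R_j$ with $\ip{\nu_j,q}=-1$. The datum is \emph{integral} if the pairs $(\nu_{j-1},\nu_j)$ are bases of one lattice.

Let $b_\pm=\d\sigma/|\d z|$ on the rod through $A_\pm$. For $t>0$, consider the chord of $P$ through $A_\pm$ whose slope $\d y/\d z$ differs by $t$ from the slope of that rod, and let $r_\pm(t)$ be the value of $z$ at its other end. The datum is \emph{stable} if, for both signs and all $t>0$,
\begin{equation}\label{stable}
\Lambda_\pm(t):=\int_0^t r_\pm^2\gamma_\pm\,\d\tau>0,\qquad\text{where}\quad
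\gamma_\pm(t):=b_\pm+\int_0^t\Big(\frac{2\mu}{r_\pm}-c\,r_\pm^2\Big)\d\tau .
\end{equation}
This is automatic if $cz^3\leq2\mu$ on $P$. Finally, a \emph{profile} is a smooth function $\Theta$ on $B$, positive in the interior, with $\Theta(A_\pm)=0$ and $|\Theta'(A_\pm)|=2b_\pm$.

A \emph{solution} for a datum is a toric K\"ahler metric with moment polygon $P$, rod vectors $\nu_j$ and scalar curvature $12cz$, such that $z^{-2}g_K$ is Einstein with $\lambda=-3\mu$ (see \S\ref{sec:polygons}). Its profile $\Theta$ describes the boundary metric transverse to the Killing field $J\nabla z$, which is $\Theta^{-1}\d y^2+\Theta\,\d\theta^2$.

\begin{theorem}\label{thm:main}
Toric conformally K\"ahler Poincar\'e-Einstein manifolds are exactly the solutions for integral data. For any datum, the following are equivalent:
\begin{enumerate}
\item the datum is stable;
\item it has a solution;
\item it has exactly one solution for every profile $\Theta$.
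\end{enumerate}
The solution depends continuously on the datum and the profile, in the $C^\infty$ topology up to the boundary. It is ASD if and only if $c=0$.
\end{theorem}

For an integral datum, the rods $R_1,\dots,R_{n-1}$ correspond to holomorphic spheres. We denote their self-intersection numbers by $-e_1,\dots,-e_{n-1}$. This sequence determines the toric manifold.

\begin{theorem}\label{thm:rods}
A finite, possibly empty, sequence of integers $(e_j)$ arises from a toric conformally K\"ahler Poincar\'e-Einstein manifold if and only if the following holds. Delete all entries $\geq3$ from the beginning and the end, and then at most one entry $2$ from each end. What remains is, up to reversal, one of
\[
\emptyset,\qquad (e)\ \text{ with } e\leq1,\qquad (1,1),\qquad(1,0),\qquad(1,-1).
\]
Each such sequence is realised by an infinite-dimensional family of metrics that are not ASD.
\end{theorem}

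The ASD case only allows $e_j\geq3$ \cite{CS}. The Chen-Teo manifold is $(1,1)$. The next result settles, for $\lambda<0$, the two problems of \cite{Ara} mentioned above.

\begin{theorem}\label{thm:limits}
\begin{enumerate}
\item Let $(M,g_0)$ be a Chen-Teo instanton, or any other toric Hermitian non-K\"ahler ALF Ricci-flat instanton. For every sufficiently small $\lambda<0$, $M$ carries an infinite-dimensional family of toric conformally K\"ahler Poincar\'e-Einstein metrics with constant $\lambda$, parametrised by profiles. If the profiles converge smoothly to a profile as $\lambda\to0$, then the metrics converge to $g_0$, smoothly on compact sets and up to equivariant diffeomorphisms.
\item Every ASD toric conformally K\"ahler Poincar\'e-Einstein metric is a smooth limit of such metrics with $c>0$, and also with $c<0$, on the same manifold. This applies to the instantons of \cite[Theorem 3]{Ara} and \cite[Theorem B]{CS}.
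\end{enumerate}
\end{theorem}

The metrics are not explicit. We obtain them from a boundary value problem for Abreu's equation. The linear functional, the crease functions and the continuity method in the space of polygons are adapted from Donaldson \cite{D02,D08}. The $C^0$ estimate follows the pattern of Wang and Zhu \cite{WZ}, and the $C^2$ estimate uses a drift Laplacian as for K\"ahler-Ricci solitons \cite{TZ}. The main additional ingredient is a first integral of the modified Toda equation, which controls the volume form of $g_K$.

\subsection*{Overview}
In \S\ref{sec:local} we reduce the Einstein equations to a boundary value problem on $P$. In \S\ref{sec:stability} we analyse stability. The a priori estimates are in \S\ref{sec:estimates}, and Theorem \ref{thm:main} is proved in \S\ref{sec:existence}. Theorems \ref{thm:rods} and \ref{thm:limits} are proved in \S\ref{sec:instantons}. Some open problems are collected in \S\ref{sec:final}.

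\section{Toric Hermitian-Einstein 4-manifolds}\label{sec:local}

\subsection{Local description}
We use the standard description of toric K\"ahler metrics \cite{Gui,Abr}. With $(x^1,x^2)=(z,y)$,
\[
g_K=u_{ij}\,\d x^i\d x^j+H^{ij}\d\theta_i\d\theta_j,\qquad H=(D^2u)^{-1},
\]
for a convex function $u$. All operators and norms refer to $g_K$, and $\Delta=\operatorname{div}\nabla$. Put
\[
N:=H^{11}=|\d z|^2,\qquad V^i:=\partial_jH^{ij}=\Delta x^i,\qquad \bX=(X_1,X_2)=(T,X):=(u_z,u_y).
\]
The $X_i$ are real parts of holomorphic coordinates. We have $\partial_{X_i}=H^{ij}\partial_j$ and $V^i=\partial_{X_i}\log\det H$. The Ricci tensor and $\nabla^2z$ are represented by the matrices $-\frac12\partial_jV^i$ and $\frac12\partial_jH^{1i}$, and the scalar curvature is $s=-\partial_iV^i$.

The metric $z^{-2}g_K$ is Einstein with $\lambda=-3\mu$ if and only if
\begin{equation}\label{einstein}
\Ric+2z^{-1}\nabla^2z=Fg_K,\qquad\text{that is,}\qquad -\tfrac12\d V^i+z^{-1}\d H^{1i}=F\,\d x^i,
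\end{equation}
where $F=3(N-\mu)/z^2-V^1/z$. For $i=1$ this says that $G=N-\frac12zV^1$ depends only on $z$ and satisfies $zG'=3(G-\mu)$. So $G=\mu+cz^3$ for a constant $c$, and
\begin{equation}\label{V1}
V^1=2N/z-2\phi,\qquad F=\phi'+N/z^2,\qquad s=12cz .
\end{equation}
Since $g_K$ is K\"ahler, $W^+=0$ if and only if $c=0$. Define
\[
q_i:=z^{-1}H^{1i}-\tfrac12V^i,\qquad U=e^v:=z^{-2}\det H .
\]
Using $N\d y-H^{12}\d z=\det H\,\d X$, we get
\begin{equation}\label{system}
q_1=\phi,\qquad \d q_2=\phi'\d y+U\d X,\qquad \d v=-2(q_1\d T+q_2\d X).
\end{equation}

Now take $(z,X)$ as coordinates, and note that $\phi''=2\phi/z^2$. Then
\begin{equation}\label{zX}
T_z=\frac1N,\qquad T_X=-y_z,\qquad y_X=\frac{z^2U}{N},\qquad v_z=-\frac{2\phi}{N},\qquad U_z=-\phi''y_X ,
\end{equation}
and $v_X=-2(q_2-\phi y_z)$. Differentiating the last identity in $X$ gives the modified Toda equation (cf.\ \cite{Ara,LL}) for $E=\det H$:
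\begin{equation}\label{toda}
(\log E)_{XX}+\cL E=0,\qquad \cL:=\partial_z^2-\frac{6cz^2\partial_z-12cz}{\mu+cz^3},\qquad \frac1N=\frac{1-zE_z/2E}{\mu+cz^3}.
\end{equation}

\subsection{Polygons}\label{sec:polygons}
Let $\ell_j$ be the affine function with gradient $\nu_j$ vanishing on $R_j$, and let $u_G=\frac12\sum_j\ell_j\log\ell_j$. A \emph{potential} is a function $u$ such that $u-u_G$ is smooth on $P$, $D^2u>0$ off the rods, and $\det D^2u\prod\ell_j$ is positive on $P$. Then $H$ is smooth on $P$, and
\begin{equation}\label{bc}
H\nu_j=0,\qquad\ip{\nu_j,V}=2\qquad\text{on }R_j .
\end{equation}
The function $\Theta=1/u_{yy}|_B$ is a profile. A solution for a datum is given by a potential, which is determined up to affine functions.

If the rod vectors are integral, potentials are exactly the smooth toric K\"ahler metrics on the associated manifold with boundary. In general, $g_K$ is still smooth in a toric chart in $\mathbb C^2$ over a neighbourhood of each point of $P$, as in \cite{D08}. We only use invariant functions and tensors. Hence maximum principles and elliptic theory apply in these charts, whether or not the datum is integral.

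Consider now a toric conformally K\"ahler Poincar\'e-Einstein manifold. By the conformal change formula, $\nabla^2z$ is $J$-invariant. So $J\nabla z$ is Killing, and $z$ can be taken as a component of the moment map. In the interior, the moment map is proper as a map to the half-plane $z>0$. By the convexity theorem \cite{LMTW} and the local normal form, its image is a convex polygon and its fibres are orbits. As $\d z\neq0$ on the boundary, there are no fixed points there, and the boundary maps onto an edge $B$. By \eqref{bc}, along $R_j$ we have $\ip{\nu_j,q}=-1$ and $N\d y-H^{12}\d z=0$. So \eqref{system} restricts to \eqref{datum}. Also $\mu=N|_B>0$ by \eqref{V1}. We obtain an integral datum. Conversely, Delzant's construction turns a solution for an integral datum into such a manifold. This proves the first assertion of Theorem \ref{thm:main}.

We record some properties of data. Write $h=\max_Pz$, $P_a=P\cap\{z\geq a\}$, and $P=\{y_-(z)\leq y\leq y_+(z)\}$. At a highest vertex, $(-1,0)$ is a non-negative combination of the two rod vectors, so $\phi(h)>0$. Since $z\phi=\mu+cz^3$ is monotone and positive at $0$,
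\begin{equation}\label{phipos}
\phi>0,\qquad\phi''>0\qquad\text{on }(0,h].
\end{equation}
On the two sides of $P$, the density $\d\sigma/|\d z|$ is $b_\pm(z)=\pm(q_2-\phi y_\pm')$. It is constant on rods and increases with $z$ at each vertex. For fixed $P$, the map $q$ is linear in the parameters $(\mu,c,b_+)$, and
\begin{equation}\label{sumb}
b_++b_-=2c|P|+\mu\,\kappa(P)
\end{equation}
for a constant $\kappa(P)$; the coefficient of $c$ is $\oint2z\,\d y$. All definitions are invariant under $y\mapsto\pm y+a+a'z$, $q_2\mapsto\pm q_2+a'q_1$.

\subsection{A boundary value problem}

\begin{proposition}\label{prop:bvp}
A potential is a solution for a datum if and only if
\begin{equation}\label{bvp}
s=12cz\ \text{ on }P,\qquad N=\mu\ \text{ on }B.
\end{equation}
\end{proposition}

\begin{proof}
Necessity follows from \eqref{V1}. Conversely, assume \eqref{bvp}. The 1-forms
\[
-\tfrac12z\,\d V^i+\d H^{1i}-(3cz^2+\tfrac12V^1)\,\d x^i
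\]
are closed. Write them as $\d\Psi^i$, with $\Psi^1=N-\frac12zV^1-\mu-cz^3$. The matrix $D\Psi$ is trace-free, and $(D\Psi)H=(\partial_{X_k}\Psi^i)$ is symmetric. So $\det D\Psi\leq0$, with equality only where $D\Psi=0$.

We have $\Psi^1=0$ on $B$. At $p_j$ we have $N=0$ and $V=-2q(p_j)$ by \eqref{bc}, so $\Psi^1(p_j)=0$. Along $R_j$, \eqref{bc} gives $\ip{\nu_j,\d\Psi}=0$. Thus on each rod either $\Psi^1\equiv0$, or $\d\Psi^2$ is a constant multiple of $\d\Psi^1$. In both cases $\int_{R_j}\Psi^1\d\Psi^2=0$. By Stokes' theorem $\int_P\det D\Psi=0$. Hence $D\Psi=0$ and $\Psi^1=0$, which together give \eqref{einstein}.
\end{proof}

By \eqref{bc}, for any potential and any smooth $f$ vanishing on $B$,
\begin{equation}\label{green}
\int_PH^{ij}f_{ij}=2\int_{\partial'P}f\,\d\sigma-\int_Psf-\int_BNf_z\,\d y .
\end{equation}

\section{The stability condition}\label{sec:stability}

\subsection{Crease functions}
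Define
\[
L(f):=2\int_{\partial'P}f\,\d\sigma-12c\int_Pzf,\qquad\|f\|:=\int_{\partial'P}|f|\,\d\sigma .
\]
For an affine function $\ell$, put $\ell_+=\max(\ell,0)$, $Q=P\cap\{\ell\geq0\}$, and $L_Q(f)=L(f1_Q)$. Along $\partial'P$, \eqref{datum} gives
\[
2\d\sigma-6cz^2\d y=-2\d(zq_2),\qquad 2z\,\d\sigma-4cz^3\d y=\mu\,\d y-\d(z^2q_2),\qquad \d q_2=\phi'\d y .
\]
We apply Stokes' theorem to these identities. First,
\begin{equation}\label{horizontal}
L(z)=\mu|B|,\qquad L\big((z-a)_+\big)=a^2\int_{P_a}\phi''>0\quad(0<a<h).
\end{equation}
Next, let $\ell_y=1$ and $\ell\leq0$ on $B$, and suppose that $\{\ell=0\}$ cuts $P$ in a chord whose ends have heights $r_1<r_2$. Let $\gamma_1,\gamma_2$ be the values of $\ip{q,\nabla\ell}$ at these ends. Changing coordinates so that $\ell=y$, we find for $r_1>0$
\begin{equation}\label{chord}
L_Q(z)=r_2^2\gamma_2-r_1^2\gamma_1,\qquad L_Q(1)=2(r_2\gamma_2-r_1\gamma_1),\qquad\gamma_1-\gamma_2=\int_Q\phi''>0 .
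\end{equation}
For $r_1=0$ the first formula reads $L_Q(z)=r_2^2\gamma_2$.

\begin{lemma}\label{lem:Lambda}
Let $\ell$ vanish on the chord through $A_\pm$ with parameter $t$, with $\ell_y=\pm1$. Then $\Lambda_\pm(t)=L(\ell_+)$, $2|Q|=\int_0^tr_\pm^2$, and $\gamma_\pm(t)$ is the value of $\ip{q,\nabla\ell}$ at the other end of the chord. A datum that has a solution is stable.
\end{lemma}

\begin{proof}
Take $A_+$ as the origin, so that $\ell=y-(y_+'(0)-t)z$. Let $\gamma=\ip{q,\nabla\ell}$ at the other end. By \eqref{chord}, $\frac{\d}{\d t}L(\ell_+)=L_Q(z)=r_+^2\gamma$. At that end $\ip{\d x,\nabla\ell}=-z\,\d t$, so
\[
\d\gamma=(\phi-z\phi')\,\d t=(2\mu/z-cz^2)\,\d t,\qquad\gamma(0)=b_+ .
\]
This proves the formulae. For a solution, the divergence theorem on $Q$ shows that $L(\ell_+)$ is the integral of $H(\nabla\ell,\nabla\ell)/|\nabla\ell|$ over the chord, which is positive.
\end{proof}

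We need two elementary facts. Integrating over the slices $z={\rm const}$ gives $\int_Pf\leq C\|f\|$ for convex $f\geq0$. If $\ell$ has Euclidean gradient of length one, then integrating $\operatorname{div}(z\ell\nabla\ell)=z+\ell\ell_z$ over $Q$ gives $\int_Qz\leq C\|\ell_+\|$. Hence there is $\eta>0$, locally uniform in the datum, such that
\begin{equation}\label{thin}
L(\ell_+)\geq\|\ell_+\|\qquad\text{whenever}\quad\max_P\ell\leq\eta|\nabla\ell| .
\end{equation}

Secondly, let $f$ be continuous and convex on $P$. Let $S\subset\partial'P$ be a finite set containing the vertices, and let $f_S$ be the largest convex function equal to $f$ on $S$. Then $f_S\geq f$, and $\|f_S-f\|\to0$ as $S$ becomes dense. The function $f_S$ is affine on the cells of a subdivision of $P$ by non-crossing chords. So for any chosen cell,
\begin{equation}\label{envelope}
f_S=\ell^0+\sum_k(\ell^k)_+ ,
\end{equation}
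with affine functions $\ell^0,\ell^k$, where $\ell^k\leq0$ on that cell.

\begin{proposition}\label{prop:uniform}
Stability is an open condition. For a stable datum there is $\delta>0$, locally uniform in the datum, such that $L(f)\geq\delta\|f\|$ for all continuous convex $f\geq0$ vanishing on $B$.
\end{proposition}

\begin{proof}
We first claim that $L(\ell_+)>0$ whenever $\ell\leq0$ on $B$ and $\ell_+\not\equiv0$. For $\ell_y=0$ this is \eqref{horizontal}. By symmetry it remains to treat $\ell=y-a-a'z$ with $a\geq y_+(0)$. By \eqref{thin} and \eqref{horizontal}, the set of such $(a,a')$ with $\ell_+\not\equiv0$ and $L(\ell_+)\leq0$ is compact. If it is not empty, then $L(\ell_+)$ attains its minimum over the half-plane $a\geq y_+(0)$ on this set. By stability $a>y_+(0)$ there, so $L_Q(1)=L_Q(z)=0$. Then \eqref{chord} gives $\gamma_1=\gamma_2=0$, contradicting $\gamma_1>\gamma_2$. This proves the claim.

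By \eqref{thin} and compactness, $L(\ell_+)\geq\delta\|\ell_+\|$ for all $\ell\leq0$ on $B$, and this persists for nearby data. In particular, stability is open.

Now take a general $f$. If $c\leq0$, then $L(f)\geq2\|f\|$. If $c>0$, apply \eqref{envelope} with the cell containing $B$. Then $\ell^0$ is a non-negative multiple of $z$, so $L(f_S)\geq\delta\|f_S\|$. Finally, $L(f)\geq L(f_S)-2\|f_S-f\|$.
\end{proof}

\subsection{Nearly Ricci-flat data}
For $\mu=0$, \eqref{stable} gives $\Lambda_\pm=2|Q|(b_\pm-c|Q|)$, while $b_++b_-=2c|P|$. So stability for small $\mu$ forces $b_\pm$ to be close to $c|P|$. The following is a partial converse.

\begin{lemma}\label{lem:near}
Consider data with $c=1$ and $\mu\to0$. Suppose that $P$ converges in the Hausdorff sense to a polygon with $|P|,|B|>0$, that $y_\pm'(0)$ and $1/b_\pm$ stay bounded, and that
\[
b_\pm(z_*)=|P|+O(\mu^{2/3}),\qquad z_*:=2\mu^{1/3}.
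\]
Then the data are stable for small $\mu$.
\end{lemma}

\begin{proof}
We treat $A_+$, drop the subscript, and write $a(t)=|Q|$. Let $t_*$ be the parameter of the chord through $(z_*,y_+(z_*))$; it may be $0$. Then $t_*$ is bounded and $a(t_*)=O(\mu^{2/3})$. Since $\gamma\geq b_+-2a$, both $\gamma$ and $\Lambda$ are positive on $(0,t_*]$. Since $\phi(z_*)=O(\mu^{2/3})$, we have $\gamma(t_*)=b_+(z_*)+O(\mu^{2/3})$. Integrating \eqref{stable} from $t_*$, with $r^2\d t=2\d a$, gives
\[
\Lambda(t)\geq2\big(a(t)-a(t_*)\big)\big(|P|-a(t)-C\mu^{2/3}\big)+2\mu\int_{t_*}^tr(\tau)^2\int_{t_*}^{\tau}\frac{\d\tau'}{r(\tau')}\,\d\tau .
\]
This is positive unless $|P|-a(t)\leq C\mu^{2/3}$. For large $t$, both $r(t)$ and $|P|-a(t)$ are uniformly comparable to $1/t$, and the double integral is comparable to $t$. So in the remaining case $t\geq\mu^{-2/3}/C$, and $\Lambda(t)\geq\mu^{1/3}/C-C\mu^{2/3}>0$.
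\end{proof}

\begin{proposition}\label{prop:connected}
For each $n\geq1$, the set of stable data with $n$ vertices $p_j$ is path-connected.
\end{proposition}

\begin{proof}
The space of polygons is a connected manifold, and the stable data form an open subset of its product with $\mathbb R^3\ni(\mu,c,b_+)$. For fixed $P$ the defining inequalities are linear, so the fibre is convex. It is not empty: take $c=1$, $b_+=|P|$ and $\mu$ small, and use \eqref{sumb} and Lemma \ref{lem:near}.
\end{proof}

\section{A priori estimates}\label{sec:estimates}

Throughout this section $u$ ranges over a sequence of solutions whose data converge. The letter $C$ and the symbol $O(1)$ denote bounds that are uniform along the sequence. They may depend on a small number $\epsilon>0$, which is always less than a tenth of the height of every $p_j$.

\subsection{Away from conformal infinity}

\begin{proposition}\label{prop:interior}
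Suppose that the limit of the data has $\d\sigma>0$ and $\mu\geq0$, and that $u\geq-C$ and $\|u\|\leq C$. Then $N\leq C$ on $P$, and for each $\epsilon$,
\begin{equation}\label{level}
v(\epsilon,X)=-2b_\pm|X|+O(1)\qquad(\pm X\geq0).
\end{equation}
Moreover, on $P_{4\epsilon}$ the function $u-u_G$ is bounded in every $C^k$, and $\det D^2u\prod\ell_j\geq1/C$.
\end{proposition}

\begin{proof}
\emph{Step 1: the bound on $N$.} The Bochner formula for the Killing field $J\nabla z$, together with \eqref{einstein}, gives
\[
\tfrac12\Delta N=|\nabla^2z|^2-FN+z^{-1}\ip{\nabla N,\nabla z}.
\]
On $B$ we have $N=\mu$. At a maximum of $N$ with $z>0$, the $J$-invariant tensor $\nabla^2z$ annihilates $\nabla z$, so $|\nabla^2z|^2=\frac12(V^1)^2$. By \eqref{V1}, at that point
\[
2(N-\mu-cz^3)^2\leq N(N-\mu+2cz^3).
\]
So $N\leq C$. Consequently $\Delta z$ and $F$ are bounded on $P_\epsilon$.

\emph{Step 2: a first integral.} We use the coordinates $(z,X)\in(0,h)\times\mathbb R$. Put $\Phi=yX-u$, so that $\Phi_X=y$, $\Phi_z=-T$, and $\Phi$ is concave in $z$. The function $\Gamma=q_2-\phi'y$ satisfies $\Gamma_z=-\phi''y$ and $\Gamma_X=U$. It takes a constant value $\Gamma_0$ on the face $z=h$ of $P$. Hence
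\begin{equation}\label{mass}
\Gamma=\Gamma_0+\int_z^h\phi''y\,\d z',\qquad\int_{\mathbb R}U(z,X)\,\d X=\int_{P_z}\phi''.
\end{equation}
Using \eqref{system} and \eqref{zX}, one checks by differentiating in $z$ and in $X$ that
\begin{equation}\label{first}
v+2\phi T+2\phi'\Phi+2\int_z^h\phi''\Phi\,\d z'+2\Gamma_0X=C_0
\end{equation}
is constant.

For $\pm X\geq0$, put $x_\pm=(z,y_\pm(z))$ and $Z=\Phi-y_\pm X$. Since $\Phi=\max_y(yX-u)$, we have $-u(x_\pm)\leq Z\leq C$. So $\int_0^h|Z|\,\d z\leq C$, uniformly in $X$. Insert $\Phi=y_\pm X+Z$ in \eqref{first}, and use the first formula of \eqref{mass} at $x_\pm$. For $z\geq\epsilon$ this gives
\begin{equation}\label{vformula}
v=-2\ip{q(x_\pm),\bX}-2\phi'Z+C_0+O(1).
\end{equation}
On $0<z<2\epsilon$, $Z$ is concave in $z$ with bounded integral. So $Z$ and $Z_z=-T-y_\pm'X$ are bounded at $z=\epsilon$. Thus $v(\epsilon,X)=C_0-2b_\pm|X|+O(1)$. The second formula of \eqref{mass} now shows that $C_0=O(1)$. This proves \eqref{level}. We also get $|T(\epsilon,X)|\leq C(1+|X|)$.

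\emph{Step 3: the $C^0$ bound.} By \eqref{phipos} and \eqref{zX}, $U$ decreases in $z$, and on $P_\epsilon$ the area element is $|U_z|\,\d z\,\d X/\phi''\leq C\,\d U\d X$. By \eqref{level}, the image of $P_\epsilon$ in the $(U,X)$-plane lies in $0<U\leq Ce^{-|X|/C}$. So $X$ and $v=\log U$ are bounded in $L^3(P_\epsilon)$. From $T_z=-v_z/2\phi$ we get $|T|\leq C(1+|X|+|v|)$. Thus $\nabla u$ is bounded in $L^3(P_\epsilon)$, and Morrey's inequality gives $|u|\leq C$ on $P_\epsilon$. In particular $Z=O(1)$ for $z\geq\epsilon$.

\emph{Step 4: the volume form.} Give the edge $z=\epsilon$ of $P_\epsilon$ the normal $(1,0)$. Let $g_{\rm ref}$ be the Guillemin metric of this labelled polygon, with K\"ahler potential $\varphi_{\rm ref}(\bX)$. Its geometry is uniformly bounded. We compare it with $g_K$ in the holomorphic coordinates. The K\"ahler potential of $g_K$ is $\varphi=\ip{x,\bX}-u$, and $D^2\varphi=H$.

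Let $x\in P_{2\epsilon}$ and $\bX=\nabla u(x)$. Let $p$ be a vertex of $P_\epsilon$ that maximises $\ip{\cdot,\bX}$; we may take it on the side of $x_\pm$. By convexity and Step 3,
\[
\ip{p,\bX}-C\leq\ip{x,\bX}\leq\ip{x_\pm,\bX}\leq\ip{p,\bX}.
\]
It follows that $\psi:=\varphi-\varphi_{\rm ref}$ is bounded. The function $\ip{\cdot,\bX}$ is monotone along the boundary from $x_\pm$ to $p$, and $\d q=\phi'\d x$ there. So $\ip{q(p)-q(x_\pm),\bX}=O(1)$.

Write $\bX=-a\nu-a'\nu'$, where $\nu,\nu'$ are the normals at $p$ and $a,a'\geq0$. If $p$ is one of the $p_j$, then $\ip{q(p),\bX}=a+a'$. Otherwise $\nu'=(1,0)$, say, and $a'\epsilon\leq\ip{p-x,\bX}\leq C$; so the same identity holds up to $O(1)$. By \eqref{vformula},
\[
\log\det D^2\varphi=-2(a+a')+O(1).
\]
The same formula holds for $\varphi_{\rm ref}$, because $e^{-a}$ and $e^{-a'}$ are the moduli of the holomorphic coordinates at $p$. So the volume forms of $g_K$ and $g_{\rm ref}$ are uniformly comparable on $P_{2\epsilon}$.

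\emph{Step 5: the $C^2$ bound.} Let $w=\frac12\tr_{g_K}g_{\rm ref}$. The Chern-Lu inequality \cite{Lu} gives
\[
\Delta\log w\geq w^{-1}\ip{\Ric,g_{\rm ref}}-Cw .
\]
The field $\nabla z=\partial_T$ is a fixed holomorphic vector field, and $\Ric=Fg_K-z^{-1}\pounds_{\partial_T}g_K$ by \eqref{einstein}. Since $|\pounds_{\partial_T}g_{\rm ref}|\leq Cg_{\rm ref}$, we get $\ip{\Ric,g_{\rm ref}}=2z^{-1}\partial_Tw+O(w)$.

Put $\mathcal D=\Delta-2z^{-1}\partial_T$. Then $\mathcal D\log w\geq-C-Cw$. Also $\mathcal D\psi\leq C-w$, because $\Delta\psi=2-w$ and $\partial_T\psi$ is a difference of moment maps. By Step 1, $\mathcal D\log(z-2\epsilon)\geq-C(z-2\epsilon)^{-2}$. For a large constant $A$, the maximum principle applied to
\[
\log w-A\psi+2\log(z-2\epsilon)
\]
gives $(z-2\epsilon)^2w\leq C$. Together with Step 4, this shows that $g_K$ and $g_{\rm ref}$ are uniformly equivalent on $P_{3\epsilon}$.

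\emph{Step 6: higher derivatives.} Since $|\d z|\leq C$, each point over $P_{4\epsilon}$ is the centre of a holomorphic coordinate ball of fixed size lying over $P_{3\epsilon}$. In it, $\log\det(g_{a\bar b})$ is bounded, and its Laplacian is a constant multiple of $s=12cz$. By the Krylov-Safonov estimate it is bounded in $C^\alpha$. A plurisubharmonic function with bounded Laplacian and positive H\"older Monge-Amp\`ere density satisfies an interior $C^{2,\alpha}$ estimate \cite{Wang}. So $\psi$ is bounded in $C^{2,\alpha}$. As $z-\partial_T\psi$ is a fixed smooth function, Schauder estimates now bound all derivatives of $\psi$. The Legendre transform gives the stated bounds on $u$.
\end{proof}

\subsection{Near conformal infinity}
Suppose now that the profiles also converge smoothly to a profile. Adding an affine function, we normalise $u_B=u|_B$ to vanish to first order at the midpoint of $B$.

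There are uniformly controlled convex functions $u_0$ with $u_0|_B=u_B$ and $u_0-u_G$ smooth. Indeed, extend $u_B-u_G|_B$ to a smooth function $k(y)$, and take $u_0=u_G+\chi(z)k(y)+Az^2$, where $\chi$ is a cut-off supported near $0$ and $A$ is large. Apply \eqref{green} to $u-u_0$. Since $H^{ij}u_{ij}=2$ and $H^{ij}(u_0)_{ij}\geq0$, we obtain
\begin{equation}\label{Lbound}
L(u)-\mu\int_Bu_z\,\d y\leq C .
\end{equation}
This bound is uniform also if $\mu\to0$.

\begin{proposition}\label{prop:compact}
If the limit is a stable datum, then modulo affine functions a subsequence converges smoothly on $P$ to a solution with the limiting profile.
\end{proposition}

\begin{proof}
Add a multiple of $z$ so that $\int_Bu_z\,\d y=0$. Averaging the supporting planes of $u$ over $B$, and using that $u_B'$ is bounded in $L^1$, gives $u\geq-C$. Now apply Proposition \ref{prop:uniform} to $(u-\max u_B)_+$ and use \eqref{Lbound}. This gives $\|u\|\leq C$, so Proposition \ref{prop:interior} applies.

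It remains to work near $B$. Define $\bar y\in B$ by $X=u_B'(\bar y)$, and put $\cE=E/(\mu\Theta(\bar y))$. Then $\cE=1$ at $z=0$, and \eqref{toda} becomes
\begin{equation}\label{todaB}
\partial_{\bar y}\big(\Theta\,\partial_{\bar y}\log\cE\big)+\mu\cL\cE=-\Theta''.
\end{equation}
Near either end of $B$, $\partial_{\bar y}\Theta\partial_{\bar y}$ is the Laplacian of a smooth rotationally symmetric metric on a disc with radial coordinate $\rho=e^{-b_\pm|X|}$. Below the vertices, $\rho^2$ is a positive smooth multiple of the function $\ell_j$ of the adjacent rod, so $\cE$ is smooth on these discs. Thus the ends of $B$ are interior points for \eqref{todaB}. Since $\Theta$ is comparable to $\rho^2$ there, \eqref{level} gives $1/C\leq\cE\leq C$ at $z=\epsilon$.

Let $k=1+\sup|\Theta''|/\mu$, $\beta=2\epsilon^2-z^2$ and $\beta_\delta=\delta+(\epsilon-z)^2$. Fix $\epsilon$ so small that $2k\epsilon^2\leq1$, and that $\cL\beta\leq-1$ and $\cL\beta_\delta\geq1$ on $[0,\epsilon]$ for all $0<\delta\leq\epsilon^2$. At an interior maximum of $\cE/\beta$, \eqref{todaB} gives $\cE/\beta\leq k$. So $\cE\leq C$.

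Next choose $\delta$ with $k\delta\leq\cE$ at $z=\epsilon$. Then $\cE\geq k\beta_\delta$ at $z=0$ and at $z=\epsilon$. At a negative interior minimum of $(\cE-k\beta_\delta)/\beta$, we would have $\cL\cE\geq k$, and the first term of \eqref{todaB} would be non-negative. This contradicts the choice of $k$. So $\cE\geq k\delta$.

Equation \eqref{todaB} is therefore uniformly elliptic in divergence form, with constant boundary values at $z=0$. The De Giorgi-Nash and Schauder estimates \cite{GT} bound $\cE$ in every $C^m$ on $z\leq\epsilon/2$. By \eqref{toda}, $1/N$ is bounded in every $C^m$, and $1/N\geq1/C$ by Proposition \ref{prop:interior}.

Integrating $y_X=\mu\Theta\cE/N$ from $X=\pm\infty$ shows that $|y-y_\pm|$ is $\rho^2$ times a positive smooth function of $(z,\rho^2)$, with uniform bounds. So $\partial_y(u-u_G)$ is bounded in every $C^m$. The identity $u_{zz}=1/N+u_{zy}^2/u_{yy}$, evaluated on a line $y={\rm const}$ away from the rods, controls the remaining function of $z$. Finally, $\det D^2u=1/E$ keeps the required lower bound. Together with Proposition \ref{prop:interior} for a smaller $\epsilon$, this proves the result.
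\end{proof}

\section{Existence and uniqueness}\label{sec:existence}

We complete the proof of Theorem \ref{thm:main}. Clearly (3) implies (2), and (2) implies (1) by Lemma \ref{lem:Lambda}.

\subsection{Uniqueness}
Let $u_1,u_2$ be solutions with the same profile. We may assume that $f=u_1-u_2$ vanishes on $B$. Subtracting the identities \eqref{green} gives
\[
0=\int_P(H_1-H_2)^{ij}f_{ij}=\int_P\big(4-\tr(H_1H_2^{-1})-\tr(H_2H_1^{-1})\big).
\]
The integrand is non-positive and vanishes only where $H_1=H_2$. So $f$ is affine.

\subsection{Openness}
Let $u$ be a solution. As in \cite{D08}, identify nearby labelled polygons with $P$ by diffeomorphisms that preserve $\ell_j$ near $R_j$ and $z$ near $B$. Transport $u-u_G$, and correct it by a small smooth function so as to have the new profile. We then look for a further correction $f$ with $f|_B=0$, of class $C^{m+4,\alpha}$ in the toric charts, with $m$ large. The metric depends smoothly on $f$ in $C^{m+2,\alpha}$.

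The linearisation of \eqref{bvp} is
\[
f\mapsto(\dot s,\dot N|_B)=\big(-\partial_i\partial_j\dot H^{ij},\ \dot H^{11}|_B\big),\qquad\dot H=-H(D^2f)H .
\]
Up to lower order terms, this is $f\mapsto(\Delta^2f,-\mu\Delta f|_B)$. The latter map is an isomorphism onto $C^{m,\alpha}\times C^{m+2,\alpha}(B)$, as one sees by solving two Dirichlet problems. So the linearisation is Fredholm of index zero. If $f$ is in its kernel, the linearisation of \eqref{green} gives $\int_P\tr(HD^2f)^2=0$. So the kernel is $\mathbb Rz$.

Now \eqref{green} with test function $z$, together with \eqref{horizontal}, shows that every potential for every datum satisfies
\begin{equation}\label{coker}
\int_Pz\,(s-12cz)+\int_B(N-\mu)\,\d y=0 .
\end{equation}
In particular $(1,0)$ spans a complement to the image of the linearisation. By the implicit function theorem we can solve $s=12cz+k$, $N|_B=\mu$, for some constant $k$. Then $k=0$ by \eqref{coker}. By Proposition \ref{prop:bvp} the new metric is Einstein. It is smooth by the regularity arguments of \S\ref{sec:estimates}.

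\subsection{The continuity method}
For each $n$ there is a solution with $n$ vertices $p_j$. For $n=1$ it is the Poincar\'e ball. For $n\geq2$ we use \cite[Theorem B]{CS}. That theorem gives, on every toric resolution of a cyclic quotient singularity with $c_1<0$, a toric scalar-flat K\"ahler metric $g_K$ and a neighbourhood of the exceptional divisor, bounded by a lens space, with a defining function $z$ such that $z^{-2}g_K$ is complete and Einstein. We take the chain $(3,\dots,3)$. The data of these solutions are stable by Lemma \ref{lem:Lambda}.

The profiles of a datum form a convex set. So by Proposition \ref{prop:connected}, any stable datum with any profile can be joined to one of these examples by a path of stable data and profiles. The set of solvable points on this path is open, and it is closed by Proposition \ref{prop:compact}. Hence (1) implies (3). Continuous dependence follows from Proposition \ref{prop:compact} and uniqueness. \qed

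\section{Gravitational instantons}\label{sec:instantons}

\subsection{Preliminaries}\label{sec:prelim}
For an integral datum, rescale $y$ so that $\det(\nu_{j-1},\nu_j)=1$. Let $m_j$ be the $y$-component of $-\nu_j$, let $z_j$ be the height of $p_j$, and let $l_j=\sigma(R_j)$ be the lattice length of $R_j$. We have $\nu_{j-1}+\nu_{j+1}=e_j\nu_j$. Solving $\ip{\nu_{j-1},q}=\ip{\nu_j,q}=-1$ at $p_j$ and using \eqref{datum}, we find
\begin{equation}\label{lattice}
\begin{gathered}
m_{j-1}+m_{j+1}=e_jm_j,\qquad\phi(z_j)=m_j-m_{j-1},\\
z_j-z_{j+1}=m_jl_j,\qquad l_j\,\phi[z_j,z_{j+1}]=2-e_j .
\end{gathered}
\end{equation}
Here $\phi[\cdot,\cdot]$ is the divided difference, equal to $\phi'$ on the diagonal. If $m_j\neq0$, the last equation follows from the others. By \eqref{phipos} the $m_j$ increase strictly, and $m_0<0<m_n$.

Conversely, suppose we are given $\mu>0$, $c$, an increasing sequence with $m_0<0<m_n$, and positive numbers $z_j,l_j$ satisfying \eqref{lattice}. They define a convex broken line. We extend its first and last edges to $z=0$. If the resulting base has positive length, we obtain an integral datum. On $R_j$ the density $\d\sigma/|\d z|$ is $1/|m_j|$.

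\subsection{Rod structures: necessity}
Since $\phi''>0$, the divided differences $\phi[z_j,z_{j+1}]$ increase strictly as we climb either side of $P$; a rod contained in $z=h$ counts as part of both sides. By \eqref{lattice}, the rods with $e_j\leq2$ are therefore consecutive, and only the first and last of them can have $e_j=2$.

If $m_{j-1}\geq0$ or $m_{j+1}\leq0$, then $e_j>1$ by monotonicity of the $m_j$. So at most two rods have $e_j\leq1$. If there are two, they are $R_k$ and $R_{k+1}$ with $m_k=-\alpha<0<\beta=m_{k+1}$, and
\[
0<\phi(z_k)=\beta-(1-e_k)\alpha,\qquad0<\phi(z_{k+2})=\alpha-(1-e_{k+1})\beta .
\]
Hence one of $e_k,e_{k+1}$ equals $1$. The necessity in Theorem \ref{thm:rods} now follows from the next lemma.

\begin{lemma}
An integral datum with $e_k=1$ and $e_{k+1}\leq-2$ is not stable.
\end{lemma}

\begin{proof}
Rescale $z$ and $g_K$ so that $z_{k+1}=1$ and $\phi(1)=1$. Then $\alpha+\beta=\mu+c=1$, and $c>0$ by \eqref{lattice}. We have $\phi(z_k)=\beta$ and $\phi(z_{k+2})\leq1-4\beta$. So $\beta<\frac14$, and $\mu\leq z_k\phi(z_k)<\frac14$. Moreover
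\[
3(c\mu^2/4)^{1/3}=\min\phi\leq\vartheta:=\min(\beta,1-4\beta)\leq\tfrac15 .
\]
As $c>\frac34$, this gives $\mu\leq\vartheta/5$. Treating $\beta\leq\frac15$ and $\beta\geq\frac15$ separately, we deduce
\begin{equation}\label{mubound}
\mu\,\frac{3-5\beta}{1-3\beta}\leq\beta .
\end{equation}

Use lattice coordinates $(w_1,w_2)$ centred at $p_{k+1}$, with $R_{k+1}$ and $R_k$ along the positive $w_1$- and $w_2$-axes. Then $z=1-\beta w_1-\alpha w_2$. Write $A_-=(a_1,a_2)$, so that $\beta a_1+\alpha a_2=1$, $a_1\geq0$ and $a_2>0$. The rod $R_{k+2}$ imposes $w_1+|e_{k+1}|w_2\leq l_{k+1}$ on $P$. Hence $l_{k+1}\geq a_1+2a_2\geq2/\alpha$. So the point $W=(2/\alpha,0)$ lies on $R_{k+1}$. Its height is $z_W=(1-3\beta)/\alpha$.

Consider the chord from $A_-$ to the point $(w,0)$ of height $z$. In Lemma \ref{lem:Lambda} we have $\ell=[a_2(w-w_1)-(w-a_1)w_2]/z$, and at that point $q=((\alpha-\phi)/\beta,-1)$. Therefore
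\[
\gamma_-=\frac{a_2\phi(z)-z}{\beta z},\qquad r_-^2\,\d t=a_2\,\d w .
\]
Let $\Lambda_0$ and $\Lambda_W$ be the values of $\Lambda_-$ for the chords to $p_{k+1}$ and to $W$. Integrating, we get
\[
\Lambda_W-\Lambda_0=\frac{2a_2}{\alpha\beta}(a_2K-1),\qquad
K=\frac{\mu}{z_W}+c\,\frac{1+z_W}{2}=\frac{1-2\beta}{\alpha}+\frac{\mu\beta(3-5\beta)}{\alpha(1-3\beta)} .
\]
By \eqref{mubound}, $K\leq\alpha$.

For the chord to $p_{k+1}$, we have $\gamma_-=\gamma_0:=(1-a_1)/\alpha$, and the area cut off is $Q_0\leq a_1/2\alpha$. For earlier chords, \eqref{stable} and $c\leq1$ give $\gamma_-\leq\gamma_0+2(Q_0-|Q|)$. Hence
\[
\Lambda_0\leq2Q_0(\gamma_0+Q_0)\leq a_1a_2/\alpha,
\]
where we used $\gamma_0+Q_0\leq(1-\beta a_1)/\alpha=a_2$. Adding the two estimates,
\[
\Lambda_W\leq\frac{a_2}{\alpha\beta}\,(\beta a_1+2\alpha a_2-2)=-\frac{a_1a_2}{\alpha}\leq0 .\qedhere
\]
\end{proof}

\subsection{Rod structures: existence}
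For each sequence in Theorem \ref{thm:rods} we construct a stable integral datum with $c>0$; Theorem \ref{thm:main} then applies. In each case we specify two consecutive $m_j$ and the heights of some central vertices. Every other vertex is placed on the branch where $\phi$ decreases, at the height given by \eqref{lattice}. Moving outwards from the centre, the values $m_j-m_{j-1}$ are unchanged across a rod with $e_j=2$ and increase across a rod with $e_j\geq3$. In all cases below, the heights therefore decrease strictly outwards, and the $l_j$ are positive.

$(a)$ Suppose that there is an index $k$ with $e_j\geq3$ for all $j\neq k$, except that $e_{k\pm1}=2$ is allowed if $e_k\leq1$. Take $m_k=0$, $m_{k+1}=1$, $z_k=z_{k+1}=1$, and $l_k$ large. Define $\mu,c$ by $\phi(1)=1$ and $\phi'(1)=(2-e_k)/l_k$. The slopes of the sides do not depend on $l_k$, so $|B|>0$ for large $l_k$. Since $(\mu,c)\to(\frac23,\frac13)$, we have $cz^3<2\mu$ on $P$, and the datum is stable.

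$(b)$ Suppose that $n=1$, or that $e_k=e_{k+1}=2$ and all other entries are $\geq3$. Take $-m_k=m_{k+1}=1$ (with $k=0$ if $n=1$), $c=1$ and $\mu$ small. Put $p_{k+1}$ on the increasing branch of $\phi$. All other vertices have height $O(\mu)$. The polygon tends to a triangle with height and base $\sqrt2$, with $|P|=1+O(\mu)$ and $b_\pm(z_*)=1$. So Lemma \ref{lem:near} applies.

$(c)$ Suppose that $e_k=1$ and $e_{k+1}=e\in\{1,0,-1\}$. Take $m_k=-1$ and $m_{k+1}=\beta$ small, with $c=1$ and $\mu=\beta^{3/2}/3$. Then $\min\phi=3\beta/36^{1/3}<\beta$. The values of $\phi$ at $p_k,p_{k+1},p_{k+2}$ are $\beta$, $1+\beta$ and $1+(e-1)\beta$. Put these three vertices on the increasing branch. Then
\[
z_k\leq\sqrt\beta<z_*,\qquad z_{k+1},z_{k+2}=1+O(\beta),\qquad l_{k+1}=\tfrac12(2-e)+O(\beta),
\]
and the remaining vertices lie below $z_*$. Above $z_*$, the polygon is within $O(\beta)$ of a trapezium of height $1$ with parallel sides $\frac12(2-e)$ and $\frac12(2+e)$. Its base is positive because $e\geq-1$, and its area is $1$. The part below $z_*$ changes the area by $O(z_*^2)=O(\beta)$. Finally $b_\pm(z_*)=1+O(\beta)$, and $\beta=O(\mu^{2/3})$. So Lemma \ref{lem:near} applies.

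These cases exhaust the list, and Theorem \ref{thm:rods} is proved. \qed

\subsection{The ASD and Ricci-flat limits}
If $c=0$, or if $\mu=0$ and $c>0$, then $\phi'$ has no zeros on $(0,h]$. So we can keep the rod vectors fixed, perturb $(\mu,c)$, and solve \eqref{lattice} for $z_j$ and $l_j$. This gives a smooth family of polygons defining the same toric manifold, with $b_\pm$ unchanged.

For $c=0$ the nearby data satisfy $cz^3<2\mu$, so they are stable. Part (2) of Theorem \ref{thm:limits} then follows from Theorem \ref{thm:main}.

We turn to part (1). By \cite[\S\S1--2]{BG}, $g_0=z^{-2}g_K$, where $g_K$ is toric K\"ahler and its moment image is a polygon $P^0$ with an edge $B$ on $z=0$ removed. The metric $g_K$ is locally asymptotic to the product of a cusp and a sphere. In particular, $H$ is bounded and $N$ is comparable to $z^2$ near $B$. The formulae of \S\ref{sec:local} hold with $\mu=0$. By \eqref{phipos} we have $c>0$, and we rescale $z$ so that $c=1$.

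The terms $V^1$ and $H^{1j}$ tend to zero at $B$. So the divergence theorem shows that the functional $L$ of $P^0$ vanishes on affine functions, and is positive on $\ell_+$ whenever $\{\ell=0\}$ meets the interior. From $\Lambda_\pm=2|Q|(b_\pm-|Q|)>0$ and \eqref{sumb} we get $b_\pm=|P^0|$. The perturbed data with $c=1$ and small $\mu>0$ are then stable by Lemma \ref{lem:near}. Theorem \ref{thm:main} gives the metrics, and it remains to prove convergence.

\emph{Coercivity.} Fix an interior point $x_0=(z_0,y_0)$. We claim that, for small $\mu$,
\begin{equation}\label{coercive}
L(f)\geq\delta\|f\|\qquad\text{for continuous convex }f\geq0\text{ with }f(x_0)=0 ,
\end{equation}
with $\delta$ independent of $\mu$. For $f=\ell_+$ this follows from \eqref{thin}, compactness, and the positivity at $\mu=0$. On affine functions, $L=O(\mu)$.

For general $f$, use \eqref{envelope} with a cell containing $x_0$, and put
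\[
D=\sum_k\|(\ell^k)_+\|+\int_Pz(f_S-f).
\]
The convex function $f-\ell^0$ has $L^1$ norm at most $CD$ near $x_0$. So it is bounded by $CD$ on a smaller disc. Since $f\geq0=f(x_0)$, it follows that $|\ell^0|\leq CD$ on $P$, and hence $\|f\|\leq CD$. On the other hand, $L(f)\geq(\delta'-C\mu)D-2\|f_S-f\|$ for some fixed $\delta'>0$. This proves \eqref{coercive}.

\emph{An $L^1$ bound.} Write the solution as $u=f+\ell$, where $\ell$ is its tangent plane at $x_0$. Since $u_B$ is bounded, $\sup_B|\ell|\leq C+C\int_Bf$. The functional in \eqref{Lbound} vanishes on $z$, and is $O(\mu)$ on $1$ and $y$. Therefore
\[
L(f)-\mu\int_Bf_z\leq C+C\mu\int_Bf .
\]
For $x\in B$ and $x'=x+t(x_0-x)$ with $0<t<1$, convexity gives
\[
-z_0f_z(x)\geq t^{-1}\big(f(x)-f(x')\big)+(y_0-y)f_y(x).
\]
Here $f(x')\leq C_t\|f\|$ and $\int_B|f_y|\leq C+C\int_Bf$. Fix $t$ small enough to absorb the terms $\int_Bf$. We get $L(f)\leq C+C\mu\|f\|$, and so $\|f\|\leq C$ by \eqref{coercive}.

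\emph{The limit.} By Proposition \ref{prop:interior}, every sequence $\mu\to0$ has a subsequence along which $f$ converges smoothly on $P^0\setminus B$. The limit $u_1\geq0$ solves \eqref{einstein} with $\mu=0$ and $c=1$, and $\|u_1\|<\infty$. Let $u_2\geq0$ be the potential of $g_0$. Along the rods near $B$, its second derivative in $z$ is $1/N=O(z^{-2})$. So $\|u_2\|<\infty$ as well.

Let $\chi(z)$ be a cut-off that vanishes for $z\leq\epsilon$ and equals $1$ for $z\geq2\epsilon$. By \eqref{V1} and \eqref{bc},
\[
\int\chi\,(H_1-H_2)^{ij}(u_1-u_2)_{ij}=\int\big(\chi''+4\chi'/z\big)(N_1-N_2)(u_1-u_2).
\]
On each slice, $\int N_i\,\d y=z^2\int U\d X\leq Cz^2$ by \eqref{mass}. By convexity, $|u_1-u_2|$ is at most the sum of the values of $u_1$ and $u_2$ at the two ends of the slice. So the right-hand side is bounded by $C\int(u_1+u_2)\,\d\sigma$, taken over $\partial'P^0\cap\{z\leq2\epsilon\}$, with $C$ independent of $\epsilon$. This tends to zero with $\epsilon$. As in \S\ref{sec:existence}, it follows that $H_1=H_2$. Thus the whole family converges to $g_0$, and Theorem \ref{thm:limits} is proved. \qed

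\section{Final remarks}\label{sec:final}

The two limits in Theorem \ref{thm:limits} take place on different manifolds. By \eqref{lattice}, $c\leq0$ forces all $e_j\geq3$, while the Chen-Teo manifold has $e_1=e_2=1$. So the Chen-Teo metrics with $\lambda<0$ have no smooth ASD limit within this class, and the three-fixed-point ASD instantons of \cite{Ara} have no Hermitian ALF limit on the same manifold. By Proposition \ref{prop:connected}, the two are nevertheless joined by a continuous family of solutions if non-integral rod vectors are allowed.

The tensor $W^-$ of the Chen-Teo instanton is not algebraically special \cite{AA}. For small $\lambda$ the same then holds for the metrics converging to it in Theorem \ref{thm:limits}(1). They are therefore neither (anti-)self-dual nor of Pleba\'nski-Demia\'nski type, which explains why they were not found within the ansatz of \cite{Ara}.

Several questions remain open. We have no closed formula for the metrics. The profile prescribes only the transverse part of the conformal infinity, and the connection form of the Killing field is determined by the solution; we do not characterise the conformal structures that arise. Finally, we have not treated K\"ahler compactifications with only one Killing field.

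\end{document}
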